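# The $Z_p^*$-theorem without the classification of finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without the classification of finite simple groups, that an isolated $p$-element of a finite group $G$ is central modulo $O_{p'}(G)$. The proof is the same for all primes and uses no character theory. It rests on a bend-and-break argument for Galois covers of the affine line in characteristic $p$.

## 1. Introduction

Let $G$ be a finite group, $p$ a prime and $P$ a Sylow $p$-subgroup. An element $x\in P$ is *isolated* if $x^G\cap P=\{x\}$.

**Theorem A.** *If $x$ is isolated, then $G=O_{p'}(G)\,C_G(x)$.*

**What was known.** For $p=2$ this is Glauberman's $Z^*$-theorem of 1966 [Gl]. It extends the Brauer–Suzuki theorem [BS], was proved by modular character theory, and is a basic tool in the classification of finite simple groups (CFSG). Waldecker [Wa] gave a local proof assuming that the simple groups involved in the centralizer are known.

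For odd $p$ the statement has been known only as a consequence of CFSG; see [Ar], [GR, Theorem 4.1], [GLS, Remark 7.8.3] and [GGLN]. Finding a proof independent of CFSG is a long-standing open problem, with partial results by Rowley [Row] and Robinson [Rob], among others. Glauberman and Lynd [GL] still record the dependence in 2026. It passes to applications: Tong-Viet [TV] points it out for his odd-prime criterion for a normal $p$-complement in terms of classes of $p$-elements.

**What is new.** We solve this problem. Our proof of Theorem A uses neither CFSG, nor the odd order theorem, nor characters. From finite group theory it needs only textbook facts, such as coprime action and Burnside's transfer theorem. For $p=2$ it is, to my knowledge, the first character-free proof of the Glauberman and Brauer–Suzuki theorems.

Along the way we obtain a geometric description of $O_{p'}(H)$ for every finite group $H$. Covers here are torsors and need not be connected.

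**Theorem B.** *Let $k$ be algebraically closed of characteristic $p$, let $p\nmid m$, and let $\iota:\mu_m(k)\to H$ be a homomorphism. The following are equivalent.*

1. *The image of $\iota$ is not contained in $O_{p'}(H)$.*
2. *Over some algebraically closed extension of $k$ there is an étale $H$-cover of $\mathbb G_m$ which at $0$ is induced from $w^m=z$ by $\iota$, and whose largest upper ramification jump at $\infty$ lies strictly between $0$ and $1$.*

For cyclic Sylow subgroups, such covers occur as primitive tails in the work of Raynaud [Ra] and Obus [Ob]. I know of no earlier proof of the general statement, even using CFSG.

**Outline.** Let $x$ be isolated of order $p$ and put $Z=\langle x\rangle$. Call a $G$-cover of $\mathbb A^1$ in characteristic $p$ *bad* if its largest jump at $\infty$, ignoring elements of conjugates of $Z$, lies strictly between $0$ and $1$. If $Z$ were normal, Riemann–Hurwitz for $G/Z$ would forbid this.

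A counterexample to Theorem A gives a cover in characteristic $0$ whose reduction contains a bad cover (Sections 5, 6 and 9). On the other hand, a bad cover with least possible jump can be deformed (Section 7), and degenerating the deformation gives a contradiction (Section 8).

**Sources of the method.** Reduction and tails come from Raynaud [Ra], patching from Harbater [Ha], and bend-and-break from Mori [Mo]. Pries [Pr] deformed and degenerated covers whose wild inertia has order $p$. We use Temkin's description of wild ramification [Te]. The convexity arguments imitate those for $p$-adic differential equations [Ke]. Covers of curves are also used, in a different way, in the preprint [OA] on Alperin's weight conjecture; we use nothing from it.

## 2. Ramification

An *$H$-cover* is a finite étale $H$-torsor, not necessarily connected. Covers can be induced along group homomorphisms.

### 2.1. Jumps

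The letter $k$ denotes an algebraically closed field of characteristic $p$, which may vary. Put $F=k((1/z))$. Let $\Gamma$ be its absolute Galois group, with upper ramification groups $\Gamma^v$.

A cover has a *local monodromy* $\rho:\Gamma\to H$ at $\infty$. The *jump* of $1\ne g\in\rho(\Gamma)$ is the largest $v\geq0$ with $g\in\rho(\Gamma^v)$. The *jump* $\sigma$ of the cover is the largest of these numbers, or $0$ if $\rho$ is trivial. It lies in $|H|^{-1}\mathbb Z$.

**Lemma 2.1.** *If a connected $H$-cover of $\mathbb A^1_k$ has jump at most $1$, then $H=\rho(\Gamma^1)$. Thus it is totally ramified at $\infty$, and it is trivial if the jump is less than $1$.*

*Proof.* Put $I^v=\rho(\Gamma^v)$. Riemann–Hurwitz gives
$$2-2\,\mathrm{genus}=|H|\left(\frac1{|I^0|}+\int_0^1\frac{dv}{|I^v|}\right).$$
The left side is at most $2$. So $I^v=H$ for $v<1$, and also for $v=1$ by left continuity. ∎

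### 2.2. Heights and depth

Call a non-archimedean field $K$ *large* if it is algebraically closed and spherically complete, $|K^\times|=\mathbb R_{>0}$, and its residue field is uncountable of characteristic $p$. Every real-valued field of residue characteristic $p$ embeds in a large field.

The points of the Berkovich affine line over $K$ are the elements of $K$ and the closed discs $\xi_{a,r}$ with $r>0$. They form a tree ordered by inclusion, with $\infty$ at the top. At a disc $\xi$ there is one *upper germ* of a path, and one *lower germ* for each residue disc. A germ corresponds to a thin open annulus. *Slopes* are always derivatives with respect to $\log r$.

We use simultaneous semistable reduction in the following form; see [ABBR] and [Te]. For an algebraic cover of $\mathbb A^1_K\setminus S$ there is a finite tree $\Sigma$, the *skeleton*, whose classical points are $S\cup\{\infty\}$. Each open disc complementary to $\Sigma$ has a disjoint union of open discs as preimage. The annulus of each edge has a disjoint union of annuli as preimage. We subdivide $\Sigma$ freely. The same description holds locally for analytic covers.

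The rest of this subsection recalls the Galois case of the theory in [Te], with the computations behind it.

Let $Y$ be an $H$-cover defined near $\xi=\xi_{a,r}$, and let $\eta$ lie over $\xi$. Let $D_\eta$ be its stabilizer. Near $\xi$, the cover $Y$ is induced from a $D_\eta$-cover. Let $P_\eta\trianglelefteq D_\eta$ be the kernel of the action on the residue curve at $\eta$. It is a $p$-group because the value group is divisible.

A general residue disc at $\eta$ is an open unit disc, with coordinate $u$ say, and its stabilizer is $P_\eta$. For $1\neq g\in P_\eta$ the function $g(u)-u$ has no zero, so it has constant absolute value $e^{-i(g)}$. Put $i(1)=\infty$ and define the *height*
$$h_\eta(g)=\sum_{g'\in P_\eta}\min\{i(g'),i(g)\}.$$
Put $h_\eta(g)=0$ for $g\notin P_\eta$. The *depth* of $Y$ at $\xi$ is
$$\delta(\xi)=\delta_Y(\xi)=\max_{g\ne1}h_\eta(g).$$
Empty maxima are $0$.

The product $\prod_{g\in P_\eta}g(u)$ is a coordinate on the quotient disc. This gives the first property.

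**(H1)** For $v>0$, the set $P_\eta^v=\{1\}\cup\{g:h_\eta(g)\ge v\}$ is the monodromy group over a general closed subdisc of $\xi$ of radius $re^{-v}$. So $re^{-\delta(\xi)}$ is the largest radius, at most $r$, of a general open subdisc on which $Y$ is trivial. The groups $P_\eta^v$ are compatible with quotients. Hence the depth of $Y/N$ is $\max_{g\notin N}h_\eta(g)$, and the depth of a fibre product is the maximum of the depths.

When $\delta(\xi)>0$ we call $P_\eta^{\delta(\xi)}$ the *top group* at $\eta$.

On an annulus of $Y$ with coordinate $u$, one has $i(g)=-\log|g(u)/u-1|$ for $g$ in its stabilizer. This remains valid at an endpoint if $u$ reduces to a uniformizer there. Together with (H1) and Herbrand's formula for the upper numbering, it gives the other properties.

**(H2)** Heights are continuous and piecewise affine along paths. Over each edge of $\Sigma$ they are affine and $D_\eta$ is constant. On a disc attached at a point $\eta_0$ over $\Sigma$, positive heights have slope $1$ and $D_\eta\le P_{\eta_0}$.

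**(H3)** If $\delta(\xi)=0$, then $Y$ has a *reduction* at $\xi$, an $H$-cover of an open subset of the residue line. The monodromy group of $Y$ on a germ at $\xi$ is the inertia group of the reduction at the corresponding point. Along the germ, the height of $g$ is its jump times the distance from $\xi$. In the tame case both covers are induced from the same Kummer equation by the same map $\mu_m\to H$, their *Kummer type*.

**(H4)** Suppose $Y$ extends to a finite ramified cover at a puncture. Near the puncture it is determined by its local monodromy, since the local ring is henselian.

- In characteristic $0$, heights are constant near the puncture. They are positive exactly for the nontrivial $p$-elements of the inertia group.
- In characteristic $p$, the slope of the height of $g$ near $\infty$ is the jump of $g$.
- If $k\subset K$ is trivially valued, a cover of $\operatorname{Spec}F$ with jump $\sigma$ defines a cover of $\{|z|>1\}$ with $\delta(\xi_{0,r})=\sigma\log r$.

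### 2.3. Convexity

Let $Y$ be defined over an affinoid $V$ in the line, and let $\psi_1,\dots,\psi_N$ generate its algebra over $\mathcal O(V)$. Since $Y$ is étale, each element $\psi$ of this algebra has a Taylor series $\psi(z+T)=\sum_n\psi^{[n]}T^n$ with coefficients in the algebra. If $c_i\in\mathcal O(V)$ are the coefficients of its characteristic polynomial, then
$$\|\psi\|_\xi:=\max_{\eta\mapsto\xi}|\psi(\eta)|=\max_i|c_i(\xi)|^{1/i}.$$
For $\xi=\xi_{a,r}\in V$ we have
$$\delta(\xi)=\max\{0,\ \log r+\lambda(\xi)\},\qquad \lambda(\xi)=\limsup_{n\to\infty}\ \max_j\frac1n\log\|\psi_j^{[n]}\|_\xi. \tag{1}$$

Indeed, $Y$ is trivial on an open disc in $V$ around a classical point if and only if the Taylor series of the $\psi_j$ at all points above it converge on that disc. Outside countably many residue discs of $\xi$, all the norms $\|\psi_j^{[n]}\|$ at a classical point equal their values at $\xi$. So (1) follows from (H1).

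Write $s_\infty(d)$ and $s_v(d)$ for the slopes of a function $d$ on the upper germ and on a lower germ $v$ at $\xi$.

**Lemma 2.2.**

(a) *If $Y$ is defined on an open annulus, then $\delta$ is convex along its skeleton.*

(b) *If $Y$ is defined on an open disc, then $\delta$ has slope at least $1$ wherever it is positive. If $\delta$ vanishes on the disc, then $Y$ is trivial there.*

(c) *If $\delta(\xi)>0$, then $d=\delta$ satisfies*
$$\sum_v\bigl(s_v(d)-1\bigr)\le s_\infty(d)-1. \tag{2}$$

Almost all terms of the sum are zero by (H2).

*Proof.* For an analytic function $c$, the function $\log|c|$ is convex along annuli and nondecreasing upwards in discs.

It also satisfies a mean value inequality. Choose finitely many germs at $\xi$, including the upper one, such that $c$ is defined on all the other residue discs. Then $\log|c(\xi)|$ is at most the average of its values at a small fixed distance along the chosen germs.

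All three properties pass to positive multiples, maxima and upper limits, hence to $\lambda$. Now use (1). For the last part of (b), monotonicity gives $\lambda(a)\le\lambda(\xi_{a,r})\le-\log r$ for every subdisc $\xi_{a,r}$, so the Taylor series at $a$ converge throughout the disc. ∎

In particular, if $Y$ is defined on the whole closed disc $\xi$ and $\delta(\xi)=0$, then its reduction is a cover of $\mathbb A^1$.

**Lemma 2.3.** *Let $Y$ be defined on a neighbourhood of the whole closed disc $\xi$. Let $d$ be continuous and affine on each germ at $\xi$, and suppose it satisfies (2). If $d\le\delta_Y$ on these germs and $d(\xi)=\delta_Y(\xi)>0$, then $s_\infty(d)\ge1$.*

*Proof.* On each lower germ, $s_v(d)\ge s_v(\delta_Y)\ge1$. Apply (2). ∎

**Lemma 2.4.** *Give $F$ an absolute value trivial on $k$ with $|z|>1$. A cover of $\operatorname{Spec}F$ has jump less than $1$ if and only if the Taylor series of its generators converge for $|T|\le|z|^\varepsilon$, for some $\varepsilon>0$. Such a cover is isomorphic to its pullback under $z\mapsto z+c$ for every $c\in k$.*

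*Proof.* The first assertion follows from (1) and the last part of (H4). The map $\psi\mapsto\sum_n\psi^{[n]}c^n$ then lifts the translation equivariantly. ∎

### 2.4. Patching

**Lemma 2.5.** *Let $\Omega\supset k(\tau)$ be a large field in which $k$ is trivially valued and $0<|\tau|<1$. Let $X$ be an $H$-cover of $\mathbb A^1_k$. Let $\mathcal T$ be an $H$-cover of $\{|z|>1\}$ over $\Omega$ that extends to a finite ramified cover at $\infty$. Suppose $X_\Omega\cong\mathcal T$ on some annulus $1<|z|<r$.*

*Then $\Omega$ embeds, as an abstract field, in a large field $K$ with $k$ trivially valued and $|\tau|>1$, and some $H$-cover of $\mathbb A^1_K$ has the local monodromy of $\mathcal T$ at $\infty$.*

*Proof.* Glue $X$ on $|z|<r$ to $\mathcal T$. By rigid GAGA the result is an algebraic cover of $\mathbb A^1_\Omega$. The element $\tau$ is transcendental over $k$, so $k(\tau)$ has an absolute value trivial on $k$ with $|\tau|>1$. Extend it to $\Omega$, embed in a large field, and extend scalars. ∎

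## 3. Reduction from characteristic zero

**Lemma 3.1.** *Let $d\geq 0$ be a function on closed discs that is continuous along paths and affine on the edges of a skeleton $\Sigma$. Assume that wherever $d$ is positive, it satisfies (2) and has slope $1$ off $\Sigma$. Assume also that $d$ vanishes near $S$, and is positive with slope less than $1$ near $\infty$.*

*Then there is a disc $\xi$ such that $d$ vanishes at and below $\xi$, and $0<s_\infty(d)<1$ at $\xi$.*

*Proof.* Among the edges on whose interior $d$ is positive with slope less than $1$, choose a lowest one. Its lower end $\xi$ is not in $S$. If $d(\xi)>0$, then (2) supplies a lower such edge. So $d(\xi)=0$, and the slope on the edge is positive.

If $d$ were positive somewhere below $\xi$, the path from there to $\xi$ would contain a segment of negative slope. This too would give a lower such edge. ∎

Suppose $g_1\cdots g_ns=1$ in $H$, where $s$ is a nontrivial $p$-element. Let $S=\{a_1,\dots,a_n\}$ consist of distinct roots of unity of order prime to $p$. Riemann's existence theorem gives an $H$-cover of $\mathbb A^1\setminus S$ over $\overline{\mathbb Q}$, with monodromy conjugate to $g_j$ at $a_j$ and to $s$ at $\infty$. Extend scalars to a large field of characteristic $0$, and call the result a *standard cover* for $(g_1,\dots,g_n,s)$.

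**Lemma 3.2.** *For a standard cover, a disc $\xi$ with $\delta(\xi)=0$ contains at most one point of $S$. It contains none if all $g_j$ are nontrivial $p$-elements.*

*Proof.* The depth is convex on $|z|>1$ and is a positive constant near $\infty$. So it is positive at $\xi_{0,r}$ for all $r\ge1$, and only these discs can contain two points of $S$. For the second assertion, argue likewise on $0<|z-a_j|<1$. ∎

**Proof of Theorem B.** If the image of $\iota$ lies in $O_{p'}(H)$, then the quotient by $O_{p'}(H)$ of a cover as in condition 2 contradicts Lemma 2.1.

Otherwise the normal closure of the image contains an element $s$ of order $p$. For any generator $y$ of the image, $s^{-1}$ is a product $y_1\cdots y_n$ of conjugates of $y$. Take a standard cover for $(y_1,\dots,y_n,s)$ over a large field whose residue field contains $k$. Choose $y$ so that the Kummer type at each $a_j$ is $\iota$.

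Lemma 3.1 with $d=\delta$ gives a disc $\xi$ at which the reduction has jump in $(0,1)$ at $\infty$. By Lemmas 2.1 and 3.2, $\xi$ contains exactly one point $a$ of $S$.

The depth vanishes below $\xi$. So the cover is trivial on every residue disc branching off the path from $a$ to $\xi$. At interior points of this path the reduction is a tame cover of $\mathbb G_m$, hence a Kummer cover. The Kummer type is therefore constant along the path, and the reduction at $\xi$ is the required cover. ∎

## 4. Depth modulo an isolated element

In Sections 4–8, $x\in G$ is isolated of order $p$. Put $Z=\langle x\rangle$ and $C=C_G(x)$.

By Sylow's theorem, a $p$-subgroup contains at most one conjugate of $x$. Hence it contains at most one conjugate of $Z$. Also $N_G(Z)=C$, and $Z$ is the only conjugate of $Z$ in $C$.

For a $G$-cover define
$$\delta'(\xi)=\max\{h_\eta(g):g\text{ lies in no conjugate of }Z\}.$$
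Define $\sigma'$ in the same way from the jumps at $\infty$. A $G$-cover of $\mathbb A^1_k$ is **bad** if $0<\sigma'<1$. Note that $\delta>\delta'$ exactly where the top group is a conjugate of $Z$.

**Lemma 4.1.** *If $Z\le P_\eta$, then $D_\eta\le C$. The function $\delta'$ satisfies (2) wherever it is positive.*

*Proof.* Suppose $Z\le P_\eta$. The group $D_\eta$ normalizes $P_\eta$, so it fixes the unique conjugate of $x$ in $P_\eta$. On the germs at $\xi$, the function $\delta'$ is then the depth of the quotient by $Z$ of the local $D_\eta$-cover.

If instead $P_\eta\neq1$ contains no conjugate of $Z$, then $\delta'=\delta$ on these germs by continuity of heights. In both cases Lemma 2.2(c) applies. ∎

**Lemma 4.2.** *Let $Y$ be a $G$-cover of $\mathbb A^1_K$. Suppose that on the ray $\{\xi_{c,r}:r>r_0\}$ the depth $\delta$ is affine and $\delta>\delta'$. Then over the annulus $|z-c|>r_0$, the cover $Y$ is induced from a $C$-cover. The points of this $C$-cover over the ray are those with top group $Z$.*

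*Proof.* Let $U$ be a residue disc branching off the ray. By (2) and Lemma 2.2(b), $\delta$ has slope $1$ at the top of $U$. By Lemma 2.2(a),(b), there is then a constant $R$ with
$$\delta(\xi_{a,r})=\max\{0,\log(r/R)\}\quad\text{throughout }U.$$

Suppose $\delta'=\delta>0$ at some point of $U$. Take the highest such point on the path upwards from it. There $s_\infty(\delta')\ge1$ by Lemma 2.3, so equality persists a little higher. This is a contradiction.

Thus $\delta>\delta'$ throughout the part $W$ of the annulus where $\delta>0$. Over $W$ the top group is a conjugate of $Z$, and by continuity it is constant along paths.

The complement of $W$ is a disjoint union of closed discs. At each of them $Y$ reduces to a cover of $\mathbb A^1$ with jump $1$. By Lemma 2.1, each component of $Y$ over such a disc is attached to the rest of $Y$ along a single germ.

Hence, for each component of $Y$ over the annulus, the part over $W$ is connected. So the component has a single top group, which its stabilizer normalizes. Since $N_G(Z)=C$, the components with top group $Z$ form the required $C$-cover. ∎

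## 5. Tame inertia

**Proposition 5.1.** *Let $X$ be a $G$-cover of $\mathbb A^1_k$ with inertia group $Z\times\langle y\rangle$ at $\infty$, where $y$ is a $p'$-element. Then $y\in O_{p'}(C)$.*

*Proof.* The local monodromy of $X$ is a product of two factors. One comes from an Artin–Schreier $Z$-cover $X_f:w^p-w=f(z)$, where $f\in k[z]$ has degree $N\ge1$ prime to $p$. The other is a Kummer cover of some type $\iota$ with image $\langle y\rangle$.

Suppose $y\notin O_{p'}(C)$. After enlarging $k$, Theorem B gives a $C$-cover $X_0$ of $\mathbb G_m$ with type $\iota$ at $0$ and jump $\sigma_0\in(0,1)$ at $\infty$.

Let $\mathcal T$ be the $C$-cover obtained from $X_0(\tau z)\times X_f$ by the multiplication map $C\times Z\to C$. When $|\tau|<1$, the cover $X_0(\tau z)$ is Kummer of type $\iota$ on $1<|z|<|\tau|^{-1}$. So $\mathcal T$ induces $X$ on that annulus. Lemma 2.5 gives a $G$-cover $Y$ of $\mathbb A^1_K$, now with $|\tau|>1$, which is induced from $\mathcal T$ near $\infty$.

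Consider the $(G\times Z)$-cover $\widetilde Y=Y\times X_f$ of $\mathbb A^1_K$, and put $\widetilde Z=\langle(x,x)\rangle$. Lift the ray $\xi_{0,e^\ell}$, $\ell\ge0$, to a path $\eta_\ell$ in $\widetilde Y$ that lies in $\mathcal T\times X_f$ for large $\ell$. Put
$$d(\ell)=\max_{g\notin\widetilde Z}h_{\eta_\ell}(g).$$
For large $\ell$ this is the depth of $X_0(\tau z)$, so
$$d(\ell)=\sigma_0(\ell+\log|\tau|)<N\ell.$$
Let $\ell_0$ be the largest $\ell\ge0$ with $d(\ell)\ge N\ell$. By continuity, $d(\ell_0)=N\ell_0$.

For $\ell>\ell_0$, the depth of $X_f$ is $N\ell>d(\ell)$. So the top group at $\eta_\ell$ is $\widetilde Z$. By (H1), both $Y$ and $\widetilde Y$ have depth $N\ell$, and $Y$ has top group $Z$ at the image of $\eta_\ell$.

By Lemma 4.2, $Y$ is induced from a $C$-cover $Y_C$ on $|z|>e^{\ell_0}$. There $d$ is the depth of $(Y_C\times X_f)/\widetilde Z$, so $d$ is convex. Consequently its slope is at most $\sigma_0$ for $\ell>\ell_0$, and
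$$N\ell_0=d(\ell_0)\ge\sigma_0(\ell_0+\log|\tau|)>0.$$

Thus $x$ still has positive height at the image of $\eta_{\ell_0}$. By Lemma 4.1, the stabilizer of $\eta_{\ell_0}$ lies in $C\times Z$. So we can divide the local cover at this point by $\widetilde Z$. The depth of this quotient extends $d$, is at most $\delta_{\widetilde Y}$, and equals $\delta_{\widetilde Y}$ at $\xi_{0,e^{\ell_0}}$. Lemma 2.3 gives $s_\infty(d)\ge1>\sigma_0$, a contradiction. ∎

## 6. Producing bad covers

**Proposition 6.1.** *Let $Y$ be either a $G$-cover of $\mathbb A^1_K$, or a standard cover for $(x_1,\dots,x_n,s)$ with all $x_j$ conjugate to $x$. Suppose $\delta'$ is positive with slope less than $1$ near $\infty$. Then at some disc $\xi$ with $\delta(\xi)=0$, the reduction of $Y$ is a bad cover.*

*Proof.* By Lemma 3.2, in both cases the reduction at any disc of depth zero is a cover of $\mathbb A^1$.

By Lemmas 3.1 and 4.1 there is a disc $\xi$ such that $\delta'$ vanishes at and below $\xi$, with $0<s_\infty(\delta')<1$. If $\delta(\xi)=0$, the reduction at $\xi$ is bad by (H3). We show that $\delta(\xi)>0$ is impossible.

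Near any point where $\delta>\delta'$, the points with top group $Z$ determine a $C$-cover inducing $Y$. Let $\overline Y$ be its quotient by $Z\,O_{p'}(C)$. The depth of $\overline Y$ is $\delta'$.

Suppose $\delta(\xi)>0$. Consider a short edge of $\Sigma$ immediately above $\xi$, together with all edges below $\xi$ on which $\delta>0$. On each of them $\delta>\delta'$. Call such an edge *ramified* if $\overline Y$ has nontrivial monodromy along it. The edge above $\xi$ is ramified, since $\delta'>0$ there.

Choose a lowest ramified edge, with lower end $\xi_1$. This end is not in $S$, because the monodromy near a point of $S$ is conjugate to $Z$.

If $\delta(\xi_1)=0$, the reduction of $Y$ at $\xi_1$ is a cover of $\mathbb A^1$ with wild inertia group $Z$. Its inertia group is therefore $Z\times\langle y\rangle$, and $y\in O_{p'}(C)$ by Proposition 5.1. So the edge is not ramified, a contradiction.

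If $\delta(\xi_1)>0$, then $\overline Y$ is defined near $\xi_1$ and has depth zero at $\xi_1$. It is trivial on every lower germ. For germs in $\Sigma$ this holds by the choice of the edge. For the other germs it holds because the monodromy lies in $Z$, by (H2). So $\overline Y$ reduces to a cover of $\mathbb A^1$ that is ramified at $\infty$ with jump less than $1$. This contradicts Lemma 2.1. ∎

## 7. A local deformation

**Lemma 7.1.** *Let $\rho:\Gamma\to I$ be a surjection onto a finite group. Suppose $Z=\rho(\Gamma^1)$ is central of order $p$, and $p$ divides $|I/Z|$. Then there is an $I$-cover $\mathcal T$ of $\operatorname{Spec}F[\tau]$ with fibre $\rho$ at $\tau=0$ and the following properties. For every algebraically closed field $K\supset k(\tau)$, its monodromy $\rho_\tau$ over $K((1/z))$ satisfies:*

(a) *$\rho_\tau$ and $\rho$ agree over a finite Galois extension of jump less than $1$;*

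(b) *for every finite separable $L/F$, the map $\rho_\tau$ modulo $Z$ is wildly ramified over $L\cdot K((1/z))$.*

*Proof.* **Step 1: the group.** Write $I=Q\rtimes\langle y\rangle$, where $Q$ is a $p$-group and $y$ has order $m$ prime to $p$. Artin–Schreier extensions have jump at least $1$, so $I/Z$ has no nontrivial $p$-quotient.

Put $J=Q\cap Z(I)$ and $J_0=\{j\in J:j^p=1\}$. Then $J\ne Q$, since otherwise $Q/Z$ would be a quotient of $I/Z$. Let $B=A/J$ be a minimal normal subgroup of $I/J$ inside $Q/J$. It is central in $Q/J$ and is an irreducible $\mathbb F_p\langle y\rangle$-module.

The module $B$ is nontrivial. Otherwise, for $a\in A\setminus J$, the map $g\mapsto[g,a]=gag^{-1}a^{-1}$ would be a nontrivial homomorphism $I/Z\to J$.

Commutation gives a bimultiplicative map $Q\times B\to J_0$. We write $B$ and $J_0$ additively when convenient. Choose a bilinear map $\kappa:B\times B\to J_0$ with
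$$\kappa(b,b')-\kappa(b',b)=[b,b'],$$
and make it $y$-invariant by averaging.

The product $a\circ a'=aa'\kappa(\bar a,\bar a')^{-1}$ makes $A$ an abelian group on which $y$ acts. By coprime action, $J$ has a $y$-invariant complement in this group. So there is a $y$-equivariant section $s:B\to A$ with
$$s(b)s(b')=\kappa(b,b')\,s(b+b'). \tag{3}$$

Put $W=\operatorname{Hom}(B,J_0)$, with evaluation pairing $\langle\ ,\ \rangle$. Regard $\kappa$ as the map $B\to W$, $b\mapsto\kappa(b,\cdot)$. Let $\Gamma$ act on $B$ and $W$ through $\rho$. The formula
$$\rho(\gamma)s(b)\rho(\gamma)^{-1}=\langle a^0_\gamma,\gamma b\rangle\,s(\gamma b) \tag{4}$$
defines a cocycle $a^0:\Gamma\to W$. It vanishes on $\Gamma^1$ because $Z$ is central.

**Step 2: Artin–Schreier data.** Tensor products are over $\mathbb F_p$. Galois groups act diagonally, and $\varphi$ denotes Frobenius on the second factor.

Call $e\in\frac1m\mathbb Z$ an *exponent* of an $\mathbb F_p\langle y\rangle$-module $V$ if $(V\otimes kz^e)^\Gamma\ne0$. This depends only on $e$ modulo $\mathbb Z$. No exponent of $B$ is an integer, and the exponents of $W$ are the negatives of those of $B$.

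Let $\theta\in(0,1)$ be the least positive exponent of $B$. Then $1-\theta$ is the largest exponent of $W$ below $1$. Choose
$$0\ne\beta\in(B\otimes kz^\theta)^\Gamma.$$

By additive Hilbert 90, $a^0_\gamma=\gamma u_0-u_0$ for some $u_0\in W\otimes F^{\rm sep}$. The element $\alpha_0=\varphi u_0-u_0$ is $\Gamma$-invariant. We change $u_0$ by an invariant element to put $\alpha_0$ in the usual reduced form: a finite sum of terms with exponents $e>0$ and $p\nmid me$. If $\alpha_0\neq 0$, its largest exponent is the jump of $F(z^{1/m},u_0)/F$, which is less than $1$.

If $\kappa(\beta)\ne0$, then $\theta$ is an exponent of $W$, so $\theta\le1-\theta$. Hence all terms of
$$\alpha=\alpha_0+\tau\kappa(\beta)$$
have exponents in $(0,1-\theta]$.

Put $\nu=\langle\alpha,\tau\beta'\rangle$, where $\beta'=d\beta/dz$. The exponents occurring in $\nu$ lie in $(-1,0]$, and they are integers because $\nu$ is invariant. So $\nu\in J_0\otimes k[\tau]$.

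**Step 3: the family.** In the universal étale cover of $\operatorname{Spec}F[\tau]$, solve
$$\varphi v-v=\tau\beta,\qquad \varphi w-w=\langle\alpha,v\rangle+\nu z,$$
with $v$ valued in $B$ and $w$ in $J_0$. Choose the solutions that vanish at a fixed point over $\tau=0$. Put $u=u_0+\kappa(v)$, so that $\varphi u-u=\alpha$.

For $\gamma$ in the fundamental group put
$$b_\gamma=\gamma v-v,\qquad a_\gamma=\gamma u-u=a^0_\gamma+\kappa(b_\gamma),\qquad c_\gamma=\gamma w-w-\langle u,b_\gamma\rangle.$$
These elements are fixed by $\varphi$, so they lie in $B$, $W$ and $J_0$ respectively. Direct calculation gives
$$b_{\gamma\gamma'}=b_\gamma+\gamma b_{\gamma'},\qquad c_{\gamma\gamma'}=c_\gamma+c_{\gamma'}+\langle a_\gamma,\gamma b_{\gamma'}\rangle.$$
By (3) and (4), it follows that
$$\gamma\longmapsto c_\gamma\,s(b_\gamma)\,\rho(\gamma)$$
is a homomorphism to $I$. It defines $\mathcal T$, whose fibre at $\tau=0$ is $\rho$.

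**Step 4: proof of (a).** The maps $\rho_\tau$ and $\rho$ agree over the Galois extension of $K((1/z))$ generated by $z^{1/m}$ and the coordinates of $u,v,w$. We apply Lemma 2.4 to this extension, with $K$ trivially valued.

Write $\Delta\psi=\psi(z+T)-\psi(z)$, and let $|T|\le|z|^\varepsilon$ with $\varepsilon>0$ small. Then
$$|\Delta\beta|\le|z|^{\theta-1+\varepsilon}<1,\qquad|\Delta\alpha|\le|z|^{-\theta+\varepsilon}<1.$$
An equation $\varphi X-X=E$ with $|E|<1$ has the convergent solution $-\sum_{j\ge0}\varphi^jE$. So $\Delta u$ and $\Delta v$ converge, and
$$\Delta v=-\tau\beta'T+R,\qquad |R|\le\max\{|z|^{\theta-2+2\varepsilon},\,|z|^{p(\theta-1+\varepsilon)}\}.$$
By the definition of $\nu$,
$$\Delta\bigl(\langle\alpha,v\rangle+\nu z\bigr)=\langle\alpha,R\rangle+\langle\Delta\alpha,v+\Delta v\rangle.$$
We have $|\alpha|\le|z|^{1-\theta}$ and $|v|=|z|^{\theta/p}$. So the right side has norm at most
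$$\max\{|z|^{-1+2\varepsilon},\ |z|^{(p-1)(\theta-1)+p\varepsilon},\ |z|^{-\theta+\theta/p+\varepsilon}\}<1.$$
Hence $\Delta w$ converges too, which proves (a).

**Step 5: proof of (b).** Enlarge $L=k((1/t))$ so that it trivializes $\rho$. Over $K((1/t))$, the map $\rho_\tau$ modulo $J$ is $\gamma\mapsto b_\gamma$. It suffices to show that this map is nontrivial.

Some coordinate $\sum\beta_nt^n$ of $\beta$ has a pole. If the map were trivial, we would have
$$\sum_{j\ge0}(\tau\beta_{np^j})^{1/p^j}=0$$
for every $n>0$ prime to $p$. This is impossible because $\tau$ is transcendental over $k$. ∎

## 8. Bend and break

**Proposition 8.1.** *There are no bad covers.*

*Proof.* Suppose there are. Among all bad covers over all fields $k$, choose one, $X$, with least jump $\sigma$. Let $\rho$ be its local monodromy and $I$ the image of $\rho$.

By Lemma 2.1, $\sigma\ge1>\sigma'$. So after conjugation $\rho(\Gamma^1)=Z$, and then $I\le C$. Since $\sigma'>0$, the prime $p$ divides $|I/Z|$. Lemma 2.1 now gives $\sigma>1$.

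**Step 1: deform the cover.** Take $\mathcal T$ from Lemma 7.1. By Hensel's lemma, an étale cover of the $\tau$-line over $F$ is constant on a small disc about $0$. Thus $\mathcal T$ is isomorphic to the constant family $\rho$ over the Tate algebra $F\{z^N\tau\}$ for some $N\geq1$.

Over a field $\Omega$ as in Lemma 2.5, the cover $\mathcal T$ therefore induces $X$ on $1<|z|<|\tau|^{-1/N}$. That lemma gives a $G$-cover $Y$ of $\mathbb A^1_K$, with $|\tau|>1$, whose local monodromy is $\rho_\tau$.

By Lemma 7.1, $\rho_\tau$ has $0<\sigma'<1$. Moreover each of $\rho$ and $\rho_\tau$ is trivialized by the other together with a cover of jump less than $1<\sigma$. By (H1) and (H4) they have the same depth near $\infty$. So
$$\delta_Y(\xi_{0,r})=\sigma\log r\quad\text{for large }r.$$

**Step 2: use minimality.** By Proposition 6.1, $Y$ reduces to a bad cover at some disc $\xi_{c,r_0}$. This cover has jump at least $\sigma$. On the ray above $\xi_{c,r_0}$, the convex function $\delta_Y$ therefore starts at $0$ with slope at least $\sigma$ and ends with slope $\sigma$. Hence $r_0=1$ and
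$$\delta_Y(\xi_{c,r})=\sigma\log r\quad\text{for all }r\ge1.$$

Let $r_1\ge1$ be the largest radius at which $\delta'=\delta$ on this ray. By Lemma 4.2, $Y$ is induced from a $C$-cover $Y_C$ on $|z-c|>r_1$. There $\delta'$ is the depth of $Y_C/Z$. It is convex, so its slope is less than $1$ throughout. If $r_1>1$, this contradicts Lemma 2.3. Thus $r_1=1$.

So $Y_C/Z$ is a cover of $|z-c|>1$ whose depth tends to $0$ as $r\to1$. Its local monodromy is $\rho_\tau$ modulo $Z$, which has jump less than $1$. By Lemma 2.4, translation does not change this local monodromy. We may therefore assume $c=0$.

Let $L=k((1/t))$ be a finite Galois extension of $F$ trivializing $\rho$. It defines a finite map $\{|t|>1\}\to\{|z|>1\}$. Pull $Y_C/Z$ back along this map. By the Schwarz lemma, the map does not increase the relative radius of a subdisc of a residue disc. So by (H1) the pullback does not increase depth.

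The depth of the pullback is thus a convex function of $a=\log|t|$ that tends to $0$ as $a\to0$. For large $a$ it equals $s_1a+s_0$, where $s_1>0$ by Lemma 7.1(b). Convexity gives
$$s_0\le0. \tag{5}$$

**Step 3: compute the sign of $s_0$ from the family.** Near $\infty$, this pullback is induced from the cover $\mathcal T/Z$ over $L[\tau]$. For $a>0$ and $b\in\mathbb R$, give $L[\tau]$ the monomial norm with $|t|=e^a$ and $|\tau|=e^b$. Let $D(a,b)$ be the value of formula (1), in the coordinate $t$, for this cover and this norm.

For $b\ne0$, the number $D(a,b)$ is the depth at $|t|=e^a$ over a large field with $k$ trivially valued and $|\tau|=e^b$. The logarithm of the norm of any element of $L[\tau]$ is a maximum of linear forms in $(a,b)$. So by (1), $D$ is convex and positively homogeneous. It is finite, hence continuous.

Let $b_0>0$ be the value of $\log|\tau|$ in $K$. For large $a$ we have $D(a,b_0)=s_1a+s_0$. By homogeneity and continuity,
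$$D(1,b)=s_1+\frac{s_0}{b_0}\,b\quad\text{for small }b\ge0.$$

On the other hand, $D(1,b)=0$ for $b\ll0$, because over $L$ the family is trivial on a small disc about $\tau=0$. A convex function that vanishes for $b\ll0$ and is positive at $0$ has positive right derivative at $0$. Hence $s_0>0$, contradicting (5). ∎

## 9. Proof of Theorem A

First let $x$ have order $p$, and let $M$ be its normal closure in $G$. Suppose some $p$-element $s\in M$ lies in no conjugate of $Z$. Write $x_1\cdots x_ns=1$ with each $x_j$ conjugate to $x$. For the corresponding standard cover, $\delta'$ is a positive constant near $\infty$ by (H4). Proposition 6.1 gives a bad cover, contrary to Proposition 8.1.

So every $p$-element of $M$ lies in a conjugate of $Z$. A $p$-subgroup contains at most one such conjugate, so $Z$ is a Sylow subgroup of $M$. Since $N_M(Z)=C_M(Z)$, Burnside's transfer theorem gives $M=O_{p'}(M)Z$. By the Frattini argument,
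$$G=M\,N_G(Z)=O_{p'}(G)\,C_G(x).$$

Now let $x\ne1$ be any isolated element, and use induction on $|G|$. By Sylow's theorem, the image of $x$ in any quotient of $G$ is isolated. By coprime action, the centralizer of its image in $G/O_{p'}(G)$ is the image of $C_G(x)$. So we may assume $O_{p'}(G)=1$, and we must show that $x$ is central.

Let $x_0\in\langle x\rangle$ have order $p$. We claim that $x_0$ is isolated. Suppose $x_0^g\in P$. Since $x$ is central in $P$, both $x$ and $x^g$ centralize $x_0^g$. So for some $c\in C_G(x_0^g)$, the elements $x$ and $x^{gc}$ lie in a common $p$-subgroup. Then $x^{gc}=x$, and $x_0^g=x_0^{gc}=x_0$.

By the first case, $x_0$ is central. Hence $O_{p'}(G/\langle x_0\rangle)=1$, and by induction $x$ is central modulo $\langle x_0\rangle$. Therefore $x^G\subseteq P$, and isolation gives $x^G=\{x\}$. ∎

Two standard consequences are thereby also proved without CFSG or characters.

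- If $O_{p'}(G)=1$, the centre of the fusion system $\mathcal F_P(G)$ is $Z(G)$.
- If $G$ has generalized quaternion Sylow $2$-subgroups, then $G/O_{2'}(G)$ has a central involution. Indeed, the unique involution of a Sylow $2$-subgroup is isolated.
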